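\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dx}{\,\mathrm{d}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Sharp spectral asymptotics with oscillations at all scales]{Sharp spectral asymptotics for the Schr\"odinger operator with potentials oscillating at all scales}
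\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the eigenvalues of $-h^2\Delta+V$ in dimension $d\geq2$ when $V$ is only H\"older continuous of exponent $s<1$, so that it may oscillate at all scales at once. Weyl's law is shown to hold with the sharp remainder $\O(h^{1-d})$ as soon as $s>5/6$ ($s>9/10$ if $d=2$). No condition on the energy is needed if $d\geq4$, and almost every energy is admissible otherwise. The sharp remainder follows for the Laplacian of a H\"older metric on a closed surface. It may fail when $s<2/3$. The proof removes the oscillations from the momentum by a multiscale normal form, and counts the states on which they cannot be removed.
\end{abstract}

\maketitle
\tableofcontents

\section{The problem}

\subsection{Context and motivation}
We are concerned with the effect of oscillations of the potential on the spectrum of
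\[
H:=P^2+V(x)\quad\text{on } L^2(\R^d)\,,\qquad P=hD\,,\quad D=-i\nabla\,,\quad h\to0\,.
\]
Two situations are understood for two-scale potentials $V(x)=q(x,x/\epsilon)$, with $q$ periodic in the fast variable.
\begin{enumerate}[\rm i.]
\item When $\epsilon\ll h$, the waves do not resolve the oscillations. On the line, and for a range of parameters, Duch\^ene and Raymond~\cite{DR} remove them by a normal form and describe the low-lying eigenvalues by an effective potential.
\item When $\epsilon=h$, waves and oscillations resonate. Dimassi~\cite{Di} obtains Weyl type asymptotics from an effective Hamiltonian.
\end{enumerate}
Both analyses need periodicity and a single fast scale. One would like to know how strong oscillations can be, when they have no structure at all, before they show in the number of eigenvalues. If the component of $V$ of wavelength $\ell$ is allowed the amplitude $\ell^s$, for every $\ell$, then $V$ is an arbitrary function of the H\"older class $C^s$. The question becomes that of the regularity needed in the sharp Weyl law
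\begin{equation}\label{eq.sharp}
N_h(E)=\W_h(E)+\O(h^{1-d})\,,\qquad \W_h(E):=\frac{\big|\{(x,\xi):|\xi|^2+V(x)<E\}\big|}{(2\pi h)^{d}}\,,
\end{equation}
where $N_h(E)$ is the number of eigenvalues of $H$ below $E$.

For smooth $V$ and non-critical $E$ this law is classical~\cite{HR,Iv98}, and the harmonic oscillator shows that its remainder cannot be improved. To our knowledge, all proofs of~\eqref{eq.sharp} in the literature need at least one derivative of $V$. There is a reason for this. The remainder $\O(h^{1-d})$ expresses that a particle needs a time of order one to turn back, and for $s<1$ the force $-\nabla V$ is only a distribution. We show that, in dimension $d\geq2$, one derivative is nevertheless not necessary.

\subsection{Results}

\begin{notation}
We put $\|V\|_{C^s}=\sup|V|+\sup_{x\neq y}|V(x)-V(y)|/|x-y|^s$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and
\[
s_d:=5/6\quad\text{if } d\geq3\,,\qquad s_2:=9/10\,.
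\]
Norms without subscript are $L^2$ norms or operator norms. Constants in $\lesssim$ depend only on $d$, $s$ and the bound $M$ below. We write $a\approx b$ if $a\lesssim b\lesssim a$.
\end{notation}

\subsubsection{The sharp remainder below one derivative}

\begin{theorem}\label{th.main}
Let $d\geq2$, $s\in(s_d,1)$ and $M\geq1$. There exists $C>0$ with the following property. Let $V$ be real, $E\in\R$, $\|V-E\|_{C^s(\R^d)}\leq M$, and assume that $V\geq E$ outside a cube $\Omega$ of integer side. Then, for all $h\in(0,1]$,
\[
|N_h(E)-\W_h(E)|\leq C\,h^{1-d}\int_\Omega\Big(|V(x)-E|+h^{\frac{2s}{2+s}}\Big)^{\frac{d-1}{2}-\frac1s}\dx x\,.
\]
\end{theorem}

\begin{remark}
The exponent $\frac{d-1}2-\frac1s$ is positive if $d\geq4$, and lies in $(-1,0)$ if $d=2,3$. Hence~\eqref{eq.sharp} holds
\begin{enumerate}[\rm i.]
\item without further condition if $d\geq4$, for instance for the number of negative eigenvalues of any compactly supported $V\in C^s$;
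\item for $d=2,3$, whenever $|\{x\in\Omega:|V(x)-E|<t\}|=\O(t)$, which is a derivative-free form of non-criticality;
\item for $d=2,3$ and almost every $E<\liminf_{|x|\to\infty}V$, by Fubini's theorem.
\end{enumerate}
\end{remark}

\begin{remark}
If $q$ is bounded and Lipschitz on $\R^{2d}$, then $\epsilon^sq(x,x/\epsilon)$ is bounded in $C^s$ for $\epsilon\in(0,1]$. The theorem therefore applies to $V_0(x)+\epsilon^sq(x,x/\epsilon)$, with $V_0\in C^s$ and $q$ compactly supported in $x$. It is uniform in the ratio $\epsilon/h$ and needs no periodicity, although the force has size $\epsilon^{s-1}$.
\end{remark}

\subsubsection{About the Laplacian on surfaces}
The theorem of Avakumovi\'c and H\"ormander~\cite{Av,Ho} extends, on surfaces, to metrics for which the geodesic equation has no classical meaning.

\begin{theorem}\label{th.surface}
Let $\Sigma$ be a closed connected oriented surface, with a Riemannian metric of class $C^s$, $s\in(9/10,1)$. As $\lambda\to\infty$, the number of eigenvalues of its Laplacian below $\lambda$ is
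\[
\frac{\operatorname{Area}(\Sigma)}{4\pi}\,\lambda+\O(\lambda^{1/2})\,.
\]
\end{theorem}

\subsubsection{An obstruction}
Some regularity is necessary, even away from turning points.

\begin{proposition}\label{prop.counter}
Let $d\geq2$ and $s\in(0,2/3)$. There is $V\in C^s(\R^d)$, equal to $1$ outside a compact set and smooth with non-vanishing gradient near $\{V=0\}$, such that
\[
\limsup_{h\to0}\,h^{d-\theta}\,|N_h(0)-\W_h(0)|=\infty\qquad\text{for all }\ \theta>\frac{4s}{2+s}\,.
\]
In particular~\eqref{eq.sharp} fails.
\end{proposition}

\begin{remark}
The critical H\"older exponent for~\eqref{eq.sharp} thus lies in $[2/3,s_d]$. We do not determine it, and we do not claim that $s_d$ is optimal.
\end{remark}

\subsection{Related results and analogies in the literature}

\subsubsection{Irregular coefficients}
The smoothness required for sharp remainders was lowered by Zielinski~\cite{Zi99}, Ivrii~\cite{Iv00}, and Bronstein and Ivrii~\cite{BI}. The last work needs first derivatives with a logarithmic modulus of continuity. Mikkelsen~\cite{Mi} dispenses with non-criticality in dimension $d\geq3$, for potentials with a sufficiently H\"older continuous gradient. These works enclose the operator between two regularized ones. For $V\in C^s$, regularizing at the scale $h$ already costs $h^{s-d}$, and the known remainders are not sharp~\cite{Zi04}. Sharp laws with singular potentials~\cite{FS,HS} concern a fixed potential at high energy, that is $P^2+h^2V$, which is a much weaker perturbation.

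\subsubsection{Effective potentials}
In~\cite{DR}, as in~\cite{DVW,Dr,Ra,CGG}, mean-zero oscillations act only at second order, through an effective potential. We follow the same principle. Here the effective potential created by the wavelengths below $h$ has size $h^{2s}\ll h$ and is invisible; see Lemma~\ref{lem.DN}. The difficulty lies in the wavelengths above $h$, each of which resonates with some directions of propagation.

\subsubsection{Velocity averaging}
An oscillation resonates with few directions only. This is the mechanism of the averaging lemmas of kinetic theory~\cite{GLPS}. Champagnat and Jabin~\cite{CJ} use it to construct Hamiltonian flows for forces with less than one derivative. We have one derivative less than they do, and construct no flow.

\subsubsection{Sum rules and multipliers}
Identity~\eqref{eq.sumrule} is a resolvent form of the trace identities of Harrell and Stubbe~\cite{HSt}, which Stubbe~\cite{St} used to prove monotonicity in $h$ of eigenvalue moments. The contour argument which follows it goes back to Pleijel~\cite{Pl}. Proposition~\ref{prop.morawetz} is modelled on the Morrey--Campanato estimates of Perthame and Vega~\cite{PV}. The rescaling near turning points is in the spirit of~\cite{Iv98}.

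\subsection{Strategy and outline}
Consider the component of $V$ of wavelength $\ell$, and average it along straight lines during a time $\ell/\delta$. The oscillating part of the force is then compensated by a correction of the momentum, at the price of a second order force $\ell^{2s-1}\delta^{-2}$. The averaged part acts only on a fraction $\delta$ of the directions (when $d\geq3$), so that its mean square size is $\ell^{s-1}\delta^{1/2}$. For $\delta=\ell^{2s/5}$ both equal $\ell^{6s/5-1}$, which is summable over dyadic scales when $s>5/6$. This normal form is built in Section~\ref{sec.normal}.

Eigenfunctions may concentrate where the averaged force is large, so that smallness on average cannot be used directly. In Section~\ref{sec.states} we introduce an explicit operator $W\geq0$ which dominates this force. We show that states on which $W$ is small do not concentrate, and deduce that there are few states on which $W$ is large.

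In Section~\ref{sec.eigenvalues}, an exact identity expresses the variation with respect to $h$ of the normalized trace of the resolvent in terms of the force. We integrate it along complex values of $h$, obtain the Weyl law for periodic potentials, and deduce Theorems~\ref{th.main} and~\ref{th.surface}. Proposition~\ref{prop.counter} is proved in Section~\ref{sec.counter}.

\section{The normal form}\label{sec.normal}

Let $s\in(s_d,1)$. Until Section~\ref{sec.periodic} included, we work at the energy $0$ and under the following assumption.

\begin{assumption}\label{ass}
$V$ is a real $\Z^d$-periodic trigonometric polynomial with frequencies $|q|\leq h^{-1/s}$, $V\leq-1/M$, $\|V\|_{C^s}\leq M$, and $h$ is small enough in terms of $d,s,M$.
\end{assumption}

We write $\{Y,Y'\}=\frac ih[Y,Y']$, and compute on Schwartz functions. Set $(\nu,\kappa)=(1,\frac25)$ if $d\geq3$, $(\nu,\kappa)=(\frac12,\frac49)$ if $d=2$, and $\gamma=s/s_d$. Then
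\begin{equation}\label{eq.exponents}
\gamma=2s(1-\kappa)=s\Big(1+\frac{\kappa\nu}2\Big)\in\Big(1,\frac65\Big)\,,\qquad \kappa(1+s)<s\,,\qquad 2-\frac1s-\kappa>\frac25\,.
\end{equation}

\subsection{Averaging along free trajectories}
For $j\geq0$, let
\[
\ell_j=2^{-j}\,,\qquad \delta_j=\ell_j^{\kappa s}\,,\qquad t_j=\ell_j/\delta_j\,.
\]
All three sequences decrease geometrically. Let $J$ be the first integer such that $\ell_J\leq h^{1/s}$, so that $\delta_J\approx h^\kappa$. Fix a real radial $\varphi\in C_c^\infty(\{|q|<2\})$, equal to $1$ for $|q|\leq1$, and put $V_{\leq j}=\varphi(\ell_jD)V$ and $V_j=V_{\leq j}-V_{\leq j-1}$ for $j\geq1$. The frequencies of $V_j$ satisfy $\frac12\leq\ell_j|q|\leq2$, and
\begin{equation}\label{eq.LP}
\|V_j\|_\infty\lesssim\ell_j^s\,,\qquad\|\nabla V_{\leq j}\|_\infty\lesssim\ell_j^{s-1}\,,\qquad V=V_{\leq J}\,.
\end{equation}
The free evolution of $V_j$ is
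\[
V_j(t):=e^{itP^2/h}V_je^{-itP^2/h}=\sum_q\widehat V_j(q)\,e^{i(q\cdot x+2th\,q\cdot D)}\,.
\]
Fix a real even $\rho\in C_c^\infty(-1,1)$ of integral $1$, put $\varkappa(\tau)=\one_{\tau>0}-\int_{-\infty}^\tau\rho$, and define the self-adjoint operators
\[
B_j=\int\rho(\tau)V_j(t_j\tau)\dx\tau\,,\qquad X_j=t_j\int\varkappa(\tau)V_j(t_j\tau)\dx\tau\,.
\]
An integration by parts gives
\begin{equation}\label{eq.homological}
\{P^2,X_j\}=B_j-V_j\,,\qquad \|B_j\|\lesssim\ell_j^s\,,\qquad\|X_j\|\lesssim t_j\ell_j^s\,.
\end{equation}

Let $\A_j$ be the space of operators $\int e^{i(q\cdot x+y\cdot D)}\dx\mathfrak m(q,y)$, where $\mathfrak m$ is a finite complex measure supported in
\[
\{q\in2\pi\Z^d\,,\ |q|\leq c_1/\ell_j\,,\ |y|\leq c_1h/\delta_j\}\,.
\]
Supports add under multiplication of operators. Hence we can fix $c_1=c_1(s,d)$ so that $\A_j$ contains every product having at most one factor among $V_i,B_i,X_i$ for each $i\leq j$. The bracket with a component of $P$ preserves $\A_j$.

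We say that $Y$ has \emph{range} $r$ if it enlarges supports by at most $r$. Elements of $\A_j$ have range $c_1h/\delta_j$, which is less than $h^{1/2}$ if $j\leq J$, because $\kappa<1/2$.

For $Y\in\A_j$ and $a=(a',a'')\in\R^{2d}$, let $Y^a$ be obtained from $Y$ by the substitution $(x,P)\mapsto(x+\ell_ja',P+\delta_ja'')$. This is a unitary conjugation. Let $\pi$ be the finite measure on $\R^{2d}$ which is the sum of the Dirac mass at $0$ and of $\langle a\rangle^{-5d}\dx a$.

\begin{lemma}\label{lem.brackets}\leavevmode
\begin{enumerate}[\rm i.]
\item If $Y$ is bounded with range $r$ and $f$ is Lipschitz, then $\|[f,Y]u\|\lesssim r\|Y\|\,\|f^\sharp u\|$, where $f^\sharp(x)=\sup_{|x'-x|\leq3dr}|\nabla f(x')|$.
\item If $i\leq j$, $Y\in\A_j$ is self-adjoint and $Y'\in\A_i$, then
\[
|\langle v,\{Y,Y'\}u\rangle|\lesssim\frac{\|Y'\|}{\ell_j\delta_i}\int\big(\|Y^au\|\,\|v\|+\|Y^av\|\,\|u\|\big)\dx\pi(a)\,.
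\]
The same holds for $Y'=P_\alpha$, $1\leq\alpha\leq d$, with $\|Y'\|/\delta_i$ replaced by $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For i., split $u$ over cubes of side $r$, and on each piece subtract from $f$ its value at the center of the cube. The images have boundedly overlapping supports.

For ii., let $\sigma=h/(\ell_j\delta_i)$. If $\sigma\geq1$, it suffices to expand the commutator. If $\sigma<1$, we use
\[
\big[e^{i(q\cdot x+y\cdot D)},e^{i(q'\cdot x+y'\cdot D)}\big]=\big(e^{i(y\cdot q'-y'\cdot q)}-1\big)\,e^{i(q'\cdot x+y'\cdot D)}e^{i(q\cdot x+y\cdot D)}\,.
\]
The variables $(\ell_jq,\delta_jy/h)$ and $(\ell_iq',\delta_iy'/h)$ are bounded on the supports of the measures. In these variables $y\cdot q'-y'\cdot q$ is a bilinear form with coefficients at most $\sigma$, because $t_j\leq t_i$. After a smooth cutoff, the scalar factor is therefore the Fourier transform of a function $K(a,b)=\O(\sigma\langle a\rangle^{-5d}\langle b\rangle^{-5d})$. This means that
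\[
[Y,Y']=\iint K(a,b)\,(Y')^b\,Y^a\dx a\dx b\,,
\]
and the estimate follows. The bracket with $P_\alpha$ multiplies $\mathfrak m$ by $-iq_\alpha$. Thus $\{Y,P_\alpha\}=\ell_j^{-1}\int K(a)Y^a\dx a$ with a fixed Schwartz function $K$.
\end{proof}

\subsection{The corrected momentum}
We remove from the force all the wavelengths below a given $\ell_m$.

\begin{proposition}\label{prop.normal}
Let $m\geq1$ and $1\leq\alpha\leq d$. There are bounded self-adjoint operators $\Phi^m$, $G^m$ and $G^m_j$, of range $h^{1/2}$, such that
\[
\{H,P_\alpha+\Phi^m\}=G^m+\sum_{j=m}^JG_j^m\,,\qquad\|\Phi^m\|\lesssim\ell_m^{\gamma/2}\,,\qquad\|G^m\|\lesssim\ell_m^{s-1}\,,
\]
and
\begin{equation}\label{eq.resonant}
|\langle v,G^m_ju\rangle|\lesssim\ell_j^{-1}\int\big(\|B_j^au\|\,\|v\|+\|B_j^av\|\,\|u\|\big)\dx\pi(a)\,.
\end{equation}
\end{proposition}

\begin{proof}
If $m>J$, take $\Phi^m=0$ and $G^m=-\partial_\alpha V$. Otherwise, put $A_{m-1}=P_\alpha$ and, for $m\leq j\leq J$,
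\[
\Phi_j=\{X_j,A_{j-1}\}\,,\qquad A_j=A_{j-1}+\Phi_j\,,\qquad\Psi_j=\{P^2,\Phi_j\}\,.
\]
By Jacobi's identity and~\eqref{eq.homological},
\begin{equation}\label{eq.jacobi}
\Psi_j=\{B_j-V_j,A_{j-1}\}+\sum_{m\leq i<j}\{X_j,\Psi_i\}\,.
\end{equation}
In particular $\Phi_j,\Psi_j\in\A_j$. Set
\[
b_j=1+\sum_{m\leq i\leq j}\frac{\|\Phi_i\|}{\delta_i}\,,\qquad e_j=\sum_{m\leq i\leq j}\frac{\|\Psi_i\|}{\delta_i}\,.
\]
Lemma~\ref{lem.brackets} gives $\|\Phi_j\|\lesssim\ell_j^s\delta_j^{-1}b_{j-1}$, hence $b_j\leq(1+C\ell_j^s\delta_j^{-2})b_{j-1}$. The series $\sum\ell_j^s\delta_j^{-2}$ converges, so that
\[
b_j\lesssim1\,,\qquad\|\Phi_j\|\lesssim\ell_j^s\delta_j^{-1}=\ell_j^{\gamma/2}\,.
\]
In the same way~\eqref{eq.jacobi} gives $e_j\leq(1+C\ell_j^s\delta_j^{-2})e_{j-1}+C\ell_j^{s-1}\delta_j^{-1}$. The last term grows geometrically, and thus $e_j\lesssim\ell_j^{s-1}\delta_j^{-1}$.

With $H_j=P^2+V_{\leq j}$, we obtain from~\eqref{eq.jacobi}
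\[
\{H_j,A_j\}-\{H_{j-1},A_{j-1}\}=\{B_j,A_{j-1}\}+\sum_{m\leq i<j}\{X_j,\Psi_i\}+\{V_{\leq j},\Phi_j\}\,.
\]
We call the first term $G_j^m$. It satisfies~\eqref{eq.resonant} by Lemma~\ref{lem.brackets} and $b_{j-1}\lesssim1$. The other two terms have norms
\[
\O\big(\ell_j^s\delta_j^{-1}e_{j-1}\big)\qquad\text{and}\qquad\O\big(\delta_j^{-1}\|\nabla V_{\leq j}\|_\infty\|\Phi_j\|\big)\,,
\]
by parts ii.\ and i.\ of the lemma respectively. Both are $\O(\ell_j^{2s-1}\delta_j^{-2})=\O(\ell_j^{\gamma-1})$, which is summable. We let $G^m$ be the sum of all these terms and of $\{H_{m-1},P_\alpha\}=-\partial_\alpha V_{\leq m-1}$, and we set $\Phi^m=\sum_j\Phi_j$.
\end{proof}

\section{Description of the states near the energy level}\label{sec.states}

\subsection{The resonant weight}
Fix an energy resolution $\mu\in[h,1]$. The corresponding time is $T=h/\mu$. Let
\[
S_0=\mu+\mu^{-1}H^2\,.
\]
Since $\|Pu\|\lesssim\|u\|+\|Hu\|$, we have
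\begin{equation}\label{eq.S0}
\mu\big(\|u\|^2+\|Pu\|^2\big)+\|Hu\|\big(\|u\|+\|Pu\|\big)\lesssim\langle u,S_0u\rangle\,.
\end{equation}
Let $\phi:\R^d\to[0,1]$ be smooth and radial, vanishing for $|\xi|^2\leq3M+1$ and equal to $1$ for large $|\xi|$. Put $g=1-\phi^2\in C_c^\infty$. The operator $1-\phi(P)$ is a convolution with a Schwartz kernel at the scale $h$, and $\|\phi(P)u\|^2\leq\langle\phi(P)u,H\phi(P)u\rangle$. Therefore
\begin{equation}\label{eq.high}
\|[V,\phi(P)]\|\lesssim h^s\,,\qquad\|u-g(P)u\|\leq\|\phi(P)u\|\lesssim\|Hu\|+h^s\|u\|\,.
\end{equation}

Let $c_0\in(0,1/2]$ be a small constant, to be fixed in Proposition~\ref{prop.morawetz}. Let $m_0$ be the first integer such that $L:=\ell_{m_0}\leq c_0T^{2/s}$. We define
\[
W=h\sum_{j=m_0}^J\ell_j^{-1-\gamma}\int g(P)(B_j^a)^2g(P)\dx\pi(a)\,,\qquad S=S_0+W\,.
\]
If the sum is not empty, then $T^2\geq h$. In that case
\begin{equation}\label{eq.mudelta}
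\mu\leq h^{1/2}\leq\delta_j\qquad\text{for all } j\leq J\,.
\end{equation}
The resonant terms of the normal form will be measured by
\[
\mathcal R(u)=\|u\|\sum_{j=m_0}^J(j-m_0+1)\,\ell_j^{-1}\int\|B_j^au\|\dx\pi(a)\,.
\]

\begin{lemma}\label{lem.force}
With a constant independent of $c_0$,
\begin{equation}\label{eq.R}
h\,\mathcal R(u)\lesssim\langle u,Wu\rangle+T^{4/5}\langle u,S_0u\rangle\,.
\end{equation}
With a constant depending on $c_0$,
\begin{equation}\label{eq.force}
|\langle u,h(\partial_\alpha V)u\rangle|\lesssim\langle u,Wu\rangle+T^{\gamma/2}\langle u,S_0u\rangle\,.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq.high}, $\|B_j^au\|\lesssim\|B_j^ag(P)u\|+\ell_j^s(\|Hu\|+h^s\|u\|)$. With $n_j=j-m_0+1$,
\[
n_j\ell_j^{-1}\|u\|\,\|B_j^ag(P)u\|\leq n_j^2\ell_j^{\gamma-1}\|u\|^2+\ell_j^{-1-\gamma}\|B_j^ag(P)u\|^2\,.
\]
Moreover $\sum n_j^2\ell_j^{\gamma-1}\lesssim1$ and $h\sum n_j\ell_j^{s-1}\lesssim h^{2-1/s}|\log h|\lesssim h^{4/5}$. Hence
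\[
h\,\mathcal R(u)\lesssim\langle u,Wu\rangle+h\|u\|^2+h^{4/5}\|u\|\,\|Hu\|\,.
\]
Since $h=T\mu\leq T$, this gives~\eqref{eq.R}. Next, Proposition~\ref{prop.normal} gives
\[
\partial_\alpha V=\{H,\Phi^{m_0}\}-G^{m_0}-\sum_jG^{m_0}_j\,.
\]
So the left side of~\eqref{eq.force} is $\O\big((L^{\gamma/2}+TL^{s-1})\langle u,S_0u\rangle+h\mathcal R(u)\big)$. Finally $L^{\gamma/2}\leq T$, $TL^{s-1}\lesssim T^{3-2/s}$, and $3-2/s>3/5>\gamma/2$.
\end{proof}

\subsection{A non-concentration estimate}
For a Schwartz function $u$, let
\[
\M=\sup_{x_0\in\R^d}\ \sup_{w\geq h/c_0}\ \frac1w\int_{|x-x_0|\leq w}\big(|u|^2+|Pu|^2\big)\dx x\,,\qquad\E=\frac1h\langle u,Su\rangle\,.
\]

\begin{proposition}\label{prop.morawetz}
If $c_0=c_0(d,s,M)$ is small enough, then $\M\lesssim\E$.
\end{proposition}

\begin{proof}
In this proof, implicit constants do not depend on $c_0$. We shall use that $\|u\|^2+\|Pu\|^2\lesssim\E$, by~\eqref{eq.S0}. Take $x_0=0$ to simplify the notation, let $w\geq h/c_0$, and put
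\[
\psi=(w^2+|x|^2)^{1/2}\,,\qquad\varpi=w^2\psi^{-3}\,.
\]
Then $\nabla^2\psi\geq\varpi$, $|\nabla\psi|\leq1$ and $|\partial^\beta\psi|\lesssim\psi^{1-|\beta|}$.

We use the multiplier $\nabla\psi\cdot P$, in which the momentum is corrected, at distance $\varrho$ from the origin, only for the wavelengths below $\min(\varrho,L)$. Let $m_1$ be the first integer $m\geq m_0$ with $\ell_m\leq h^{1/2}$, and put $\varrho_m=\max(\ell_m,h^{1/2})$. Let $\vartheta:\R^d\to[0,1]$ be smooth, with $\vartheta=0$ for $|x|\leq1$ and $\vartheta=1$ for $|x|\geq2$. Define
\[
\chi_{m_0}=\vartheta(x/\varrho_{m_0})\,,\qquad\chi_m=\vartheta(x/\varrho_m)-\vartheta(x/\varrho_{m-1})\quad(m_0<m\leq m_1)\,,\qquad\chi_*=1-\sum_m\chi_m\,.
\]
Then $\chi_*$ is supported in $|x|\leq2h^{1/2}$. For $m>m_0$, we have $\varrho_m\approx\ell_m$, and $\chi_m$ is supported in $\varrho_m\leq|x|\leq4\varrho_m$. With $\Theta_m=\chi_m\partial_\alpha\psi$ and $\Re Y=(Y+Y^*)/2$, let
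\[
\mathcal K=\Re\sum_\alpha\Big(\partial_\alpha\psi\,P_\alpha+\sum_{m=m_0}^{m_1}\Theta_m\Phi^m\Big)\,.
\]
The dependence of $\Theta_m$ and $\Phi^m$ on $\alpha$ is understood. Proposition~\ref{prop.normal} yields
\begin{multline*}
\{H,\mathcal K\}=2P\cdot(\nabla^2\psi)P-\frac{h^2}2\Delta^2\psi-\chi_*\nabla\psi\cdot\nabla V\\
+\Re\sum_{\alpha,m}\Big(\{P^2,\Theta_m\}\Phi^m+\Theta_mG^m+\sum_{j=m}^J\Theta_mG_j^m\Big)\,.
\end{multline*}
We take the expectation in $u$. The left side is at most $2h^{-1}\|Hu\|\,\|\mathcal Ku\|\lesssim\E$, by~\eqref{eq.S0}. The first term on the right is at least $2\int\varpi|Pu|^2$. We estimate the other five.
\begin{enumerate}[\rm (a)]
\item By summation over dyadic shells, $h^2\int\psi^{-3}|u|^2\lesssim h^2w^{-2}\M\leq c_0^2\M$.
\item The term with $\chi_*$ is $\O(h^{1-1/s}h^{1/2}\M)=\O(h^{3/10}\M)$, by~\eqref{eq.LP}.
\item We have $|\{P^2,\Theta_m\}u|\lesssim|x|^{-1}(|u|+|Pu|)$ on the support of $\chi_m$, and $\Phi^m$ has range $h^{1/2}$. A shell $|x|\approx\varrho\geq h^{1/2}$ thus contributes $\O(\ell_m^{\gamma/2}\min(\M,\varrho^{-1}\E))$. There are $\O(1)$ shells for each $m>m_0$, and $\O(|\log L|)$ shells with $\varrho\leq1$ for $m=m_0$. The total is $\O(L^{\gamma/2}|\log L|\,\M+\E)$.
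\item For $m>m_0$, $|\langle\Theta_mu,G^mu\rangle|\lesssim\ell_m^{s-1}\ell_m\M$, and these terms add up to $\O(L^s\M)$. For $m=m_0$ we use $L^{s-1}\|u\|^2\leq C(c_0)T^{-1}\|u\|^2\leq C(c_0)\E$.
\item We apply~\eqref{eq.resonant} with $v=\Theta_mu$. By Lemma~\ref{lem.brackets} i.,
\[
\|B_j^a\Theta_mu\|-\|B_j^au\|\lesssim\frac{h\ell_j^s}{\delta_j}\Big\|\frac u{\varrho_m+|x|}\Big\|\lesssim\frac{h\ell_j^s}{\delta_j}\Big(\frac\M{\varrho_m}\Big)^{1/2}.
\]
By~\eqref{eq.exponents}, $\sum_jh\ell_j^{s-1}\delta_j^{-1}\lesssim h^{2-1/s-\kappa}\leq h^{2/5}$, while $\sum_m\varrho_m^{-1/2}\lesssim h^{-1/4}$. The terms $\Theta_mG_j^m$ thus contribute $\O(\mathcal R(u)+h^{3/20}\M^{1/2}\|u\|)$, which is $\O(\E+h^{3/20}\M)$ by~\eqref{eq.R}.
\end{enumerate}
Since $L\leq c_0$, we have proved
\begin{equation}\label{eq.absorb}
\int\varpi|Pu|^2\lesssim\big(c_0^{1/4}+h^{3/20}\big)\M+C(c_0)\E\,.
\end{equation}
To recover $u$ itself, we write
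\[
\Re\langle\varpi u,Hu\rangle=\int\varpi\big(|Pu|^2+V|u|^2\big)-\frac{h^2}2\int(\Delta\varpi)|u|^2\,.
\]
Here $V\leq-1/M$, $h^2|\Delta\varpi|\lesssim c_0^2\varpi$ and $\varpi\leq1/h$. For small $c_0$, it follows that $\int\varpi|u|^2\lesssim\int\varpi|Pu|^2+\E$. As $\varpi\gtrsim1/w$ for $|x|\leq w$, taking the supremum over $x_0$ and $w$ shows that $\M$ is bounded by the right side of~\eqref{eq.absorb}. We absorb the first term by choosing $c_0$ and $h$ small.
\end{proof}

From now on $c_0$ is fixed. We turn the last estimate into a pointwise bound which sees only the neighborhood of the energy shell.

\begin{lemma}\label{lem.restriction}
Let $\mu\leq\delta\leq1$ be such that $(h/\delta)^s\lesssim\delta$. Let $b$ be smooth and supported in $\operatorname{supp}g$. Then, for all $x_0\in\R^d$,
\[
|(b(P)u)(x_0)|^2\lesssim h^{-d}\langle u,Su\rangle\sum_{|\beta|\leq2}\int\frac{\delta\,|(\delta\partial)^\beta b(\xi)|^2}{(|\xi|^2+V(x_0))^2+\delta^2}\dx\xi\,.
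\]
\end{lemma}

\begin{proof}
Put $\tilde b=b/(|\xi|^2+V(x_0)-i\delta)$ and $v=Hu+(V(x_0)-V-i\delta)u$, so that $b(P)u=\tilde b(P)v$. Let $w=h/\delta$ and $\omega=\langle(x-x_0)/w\rangle$. By the Cauchy--Schwarz inequality and Plancherel's formula,
\[
|(\tilde b(P)v)(x_0)|^2\lesssim h^{-d}\,\|\omega^{-2}v\|^2\sum_{|\beta|\leq2}\|(\delta\partial)^\beta\tilde b\|^2\,.
\]
On $\operatorname{supp}g$, applying $\delta\partial$ to $(|\xi|^2+V(x_0)-i\delta)^{-1}$ does not increase its order of magnitude. Moreover $|V-V(x_0)|\lesssim w^s\omega\lesssim\delta\omega$. Proposition~\ref{prop.morawetz} then gives
\[
\|\omega^{-2}v\|^2\lesssim\|Hu\|^2+\delta^2\|\omega^{-1}u\|^2\lesssim\mu\langle u,Su\rangle+\delta^2w\M\lesssim\delta\langle u,Su\rangle\,.\qedhere
\]
\end{proof}

\subsection{Counting the resonant states}
A $\Z^d$-periodic operator $Y$ has Floquet fibers $Y(k)$, $k\in[0,2\pi)^d$. We denote by
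\[
\Tr Y=(2\pi)^{-d}\int\tr Y(k)\dx k
\]
its trace per unit volume, and we put $\|Y\|_p=(\Tr|Y|^p)^{1/p}$. Form inequalities between periodic operators hold in almost every fiber. Since $\Tr(YY^*)$ is the square of the Hilbert--Schmidt norm of $\one_{[0,1]^d}Y$, we have, for $Y$ with a smooth kernel,
\begin{equation}\label{eq.kernel}
\Tr(YS^{-1}Y^*)=\int_{[0,1]^d}\ \sup_{u\neq0}\frac{|(Yu)(x)|^2}{\langle u,Su\rangle}\dx x\,.
\end{equation}

\begin{proposition}\label{prop.trace}
We have $\Tr\big(g(P)S^{-1}g(P)\big)\lesssim h^{-d}$ and $\Tr(WS^{-1})\lesssim h^{-d}\mu T^\gamma$.
\end{proposition}

\begin{proof}
The first bound is~\eqref{eq.kernel} and Lemma~\ref{lem.restriction} with $\delta=1$. For the second, fix $j\in[m_0,J]$ and $a$, and drop the index $j$ from $\ell_j,\delta_j,t_j$. We claim that
\begin{equation}\label{eq.claim}
\Tr\big(B_j^ag(P)S^{-1}g(P)B_j^a\big)\lesssim h^{-d}\langle a\rangle^{2d}\ell^{2s}\delta^\nu\,.
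\end{equation}
As $\ell^{2s}\delta^\nu=\ell^{2\gamma}$ and $\langle a\rangle^{2d}$ is $\pi$-integrable, this implies
\[
h^d\Tr(WS^{-1})\lesssim h\sum_{j\geq m_0}\ell_j^{\gamma-1}\lesssim hL^{\gamma-1}\leq hT^{\gamma-1}=\mu T^\gamma\,.
\]

Let $U=V_j(\cdot+\ell a')$. We have $(B_j^ag(P)u)(x)=(b(x,P)u)(x)$, where $b(\cdot,\xi)=p(D,\xi)U$ and
\[
p(q,\xi)=\tilde\varphi(\ell q)\,g(\xi)\,\widehat\rho\Big(t\big(2q\cdot(\xi+\delta a'')+h|q|^2\big)\Big)\,.
\]
Here $\widehat\rho(\sigma)=\int\rho(\tau)e^{i\sigma\tau}\dx\tau$, and $\tilde\varphi$ is a cutoff to $\frac14\leq|q|\leq4$ which equals $1$ for $\frac12\leq|q|\leq2$. Put $r=\max(\ell,h)/\delta$. Since $t|q|\approx1/\delta$ on the support of $p$,
\begin{equation}\label{eq.symbol}
|(\delta\partial_\xi)^\beta\partial_q^{\beta'}p(q,\xi)|\lesssim(r\langle a\rangle)^{|\beta'|}\Big\langle\frac{e\cdot\xi-c}\delta\Big\rangle^{-1}\one_{\operatorname{supp}g}(\xi)
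\end{equation}
for $|\beta|\leq2$ and $|\beta'|\leq d$, where $e=q/|q|$ and $c=c(q,a)\in\R$.

We have $r^s\lesssim\delta$. If $\ell\geq h$, this follows from $\kappa(1+s)<1$. If $\ell<h$, it follows from $\delta\gtrsim h^\kappa$ and $\kappa(1+s)<s$. Together with~\eqref{eq.mudelta}, this allows us to apply Lemma~\ref{lem.restriction} to $b(x,\cdot)$. It also allows us, for $x$ in a ball $Q$ of radius $r$ and center $x_Q$, to replace $V(x)$ by $V(x_Q)$ in the resulting bound. Thus the part of the integral~\eqref{eq.kernel} over $Q$ is at most a constant times
\begin{equation}\label{eq.overQ}
h^{-d}\sum_{|\beta|\leq2}\int_Q\|(\delta\partial_\xi)^\beta b(x,\cdot)\|_{\mathfrak h}^2\dx x\,,\qquad\mathfrak h=L^2\Big(\frac{\delta\dx\xi}{(|\xi|^2+V(x_Q))^2+\delta^2}\Big)\,.
\end{equation}

On a sphere of radius $R$, the normalized measure of a slab of width $\delta$ is $\O((\delta/R)^\nu)$, whatever the position of the slab. This is the only place where the dimension matters. In polar coordinates,~\eqref{eq.symbol} and $V(x_Q)\leq-1/M$ therefore give
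\[
\big\|\partial_q^{\beta'}(\delta\partial_\xi)^\beta p(q,\cdot)\big\|_{\mathfrak h}\lesssim r^{|\beta'|}\langle a\rangle^d\delta^{\nu/2}\,.
\]
An $\mathfrak h$-valued Fourier multiplier with these bounds has norm $\O(\langle a\rangle^d\delta^{\nu/2})$ on $L^2$ with the weight $\langle(x-x_Q)/r\rangle^{-2d}$. Indeed, on the Fourier side, its adjoint acts on a rescaled Sobolev space $H^d$, where Leibniz' rule applies. Since $|U|\lesssim\ell^s$, the quantity~\eqref{eq.overQ} is $\O(h^{-d}\langle a\rangle^{2d}\delta^\nu\ell^{2s}r^d)$. Covering the unit cube by $\O(r^{-d})$ balls, we get~\eqref{eq.claim}.
\end{proof}

The next statement is all that we retain from this section. Its second part says that the mean square change of momentum during the time $T$, for the states of energy $\O(\mu)$, is $\O(T^\gamma)$.

\begin{proposition}\label{prop.key}
Let $\mu\in[h,1]$ and $T=h/\mu$.
\begin{enumerate}[\rm i.]
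\item For fixed $p\geq d+1$, $\|(H-i\mu)^{-1}\|_p^p\lesssim h^{-d}\mu^{1-p}$.
\item The operator $Z=S_0^{-1/2}h(\partial_\alpha V)S_0^{-1/2}$ is a sum $Z'+Z''$ of periodic operators, with
\[
\|Z'\|_2^2\lesssim h^{-d}\mu T^\gamma\,,\qquad\|Z''\|^2\lesssim T^\gamma\,.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $W'\geq W$, let $Y=S_0^{-1/2}W'S_0^{-1/2}$. Then
\begin{equation}\label{eq.truncated}
\Tr\big(Y(1+Y)^{-1}\big)=\Tr\big(W'(S_0+W')^{-1}\big)\leq\Tr(W'S^{-1})\,.
\end{equation}

Take first $W'=W+\mu g(P)^2$. The right side is $\O(h^{-d}\mu)$ by Proposition~\ref{prop.trace}. If $\mu$ is smaller than a suitable constant, then~\eqref{eq.high} gives $\|g(P)u\|\geq\|u\|/2$ on the range of $\one_{|H|\leq\mu}$, so that $Y\geq1/8$ there. By the min-max principle in each fiber,
\[
\Tr\one_{|H|\leq\mu}\lesssim h^{-d}\mu\,.
\]
This holds for all $\mu\in[h,1]$, because $\Tr\one_{H\leq\lambda}\lesssim h^{-d}(\lambda+M)^{d/2}$ by comparison with $P^2-M$. A dyadic summation of these two bounds proves i.

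Take now $W'=W$. By~\eqref{eq.force}, $\pm Z\leq CY+\varepsilon$ with $\varepsilon=CT^{\gamma/2}$. Also $\|Z\|\lesssim1$, by $h\partial_\alpha V=i[P_\alpha,H]$ and~\eqref{eq.S0}. Let $Z''=\max(-\varepsilon,\min(Z,\varepsilon))$ and $Z'=Z-Z''$. In each fiber, the $n$-th largest positive eigenvalue of $\pm Z'$ is $\O(\min(1,y_n))$, where $y_n$ is the $n$-th largest eigenvalue of $Y$. Hence $\|Z'\|_2^2\lesssim\Tr(Y(1+Y)^{-1})$. We conclude by~\eqref{eq.truncated} and Proposition~\ref{prop.trace}.
\end{proof}

\section{Asymptotic analysis of the eigenvalues}\label{sec.eigenvalues}

For $Q\subset\R^d$, we denote by $\W_h(V,Q)$ the volume of $\{x\in Q\,,\ |\xi|^2+V(x)<0\}$ divided by $(2\pi h)^d$.

\subsection{Periodic potentials}\label{sec.periodic}

\begin{proposition}\label{prop.periodic}
Under Assumption~\ref{ass}, $\big|\Tr\one_{H<0}-\W_h(V,[0,1]^d)\big|\lesssim h^{1-d}$.
\end{proposition}

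\begin{proof}
Let $n=d+2$. For $\Re z>0$, and whenever the inverse exists, put
\[
R=(zD^2+V-\zeta)^{-1}\,,\qquad F(z,\zeta)=z^{d/2}\Tr R^n\,.
\]

\smallskip\noindent\textbf{The sum rule.}
The fibers of $D$ are $D+k$ on the torus. The function $k\mapsto\tr((D+k)_\alpha R(k)^n)$ is smooth and periodic, so that its derivative in $k_\alpha$ has mean zero. Since $\partial_{k_\alpha}R=-2zR(D+k)_\alpha R$, we get
\[
d\,\Tr R^n=2z\sum_\alpha\sum_{l+l'=n+1}\Tr\big(D_\alpha R^lD_\alpha R^{l'}\big)\,,
\]
where $l,l'\geq1$. By cyclicity,
\[
2\Tr(D_\alpha R^lD_\alpha R^{l'})=2\Tr(D_\alpha^2R^{n+1})+\Tr\big([D_\alpha,R^l][D_\alpha,R^{l'}]\big)\,.
\]
Together with $\partial_z\Tr R^n=-n\Tr(D^2R^{n+1})$, this gives
\begin{equation}\label{eq.sumrule}
z\,\partial_zF=\frac12z^{d/2+1}\sum_\alpha\sum_{l+l'=n+1}\Tr\big([D_\alpha,R^l][D_\alpha,R^{l'}]\big)\,.
\end{equation}
We have $[D_\alpha,R]=iG$ with $G=R(\partial_\alpha V)R$. Up to sign, the double sum in~\eqref{eq.sumrule} thus consists of $\O(1)$ terms $\Tr(R^lGR^{l'}G)$, now with $l,l'\geq0$ and $l+l'=n-1$.

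\smallskip\noindent\textbf{Complex values of $h$.}
Let $\mathcal C$ be the polygonal path through $-2M$, $-2M+i$, $i$ and $ih$. Let $\zeta\in\mathcal C$, $z=h^2e^{-i\theta}$ with $0\leq\theta\leq\pi/4$, and $\mu=\min(1,\theta+|\zeta|)$. We claim that
\begin{equation}\label{eq.compare}
\|(H-i\mu)R\|+\|R(H-i\mu)\|\lesssim1\,.
\end{equation}
Let $f=(e^{-i\theta}P^2+V-\zeta)u$. On the last segment of $\mathcal C$, the real and imaginary parts of $\langle u,f\rangle$ give
\[
\|Pu\|^2\geq M^{-1}\|u\|^2-\|u\|\,\|f\|\,,\qquad\sin\theta\,\|Pu\|^2+|\zeta|\,\|u\|^2\leq\|u\|\,\|f\|\,.
\]
Hence $\mu\|u\|\lesssim\|f\|$. On the first and second segments, the same bound follows from the real and the imaginary part respectively. Then $\|P^2u\|\lesssim\|f\|+\|u\|$, and
\[
(H-i\mu)u=f+(1-e^{-i\theta})P^2u+(\zeta-i\mu)u
\]
has norm $\O(\|f\|)$. The adjoint operator is the complex conjugate one, so that $R$ exists and~\eqref{eq.compare} holds.

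By~\eqref{eq.compare}, $\|R\|\lesssim\mu^{-1}$, and $R$ satisfies the bounds of Proposition~\ref{prop.key} i. Since $\mu S_0=|H-i\mu|^2$, we also have $hG=\mu^{-1}U_1(Z'+Z'')U_2$ with $\|U_1\|,\|U_2\|\lesssim1$. H\"older's inequality yields
\begin{align*}
h^2\mu^2|\Tr(R^lGR^{l'}G)|&\lesssim\|R\|^{n-1}\|Z'\|_2^2+\|R\|_{2n-2}^{n-1}\|Z'\|_2\|Z''\|+\|R\|_{n-1}^{n-1}\|Z''\|^2\\
&\lesssim h^{-d}\mu^{2-n}(h/\mu)^\gamma\,.
\end{align*}
Therefore
\begin{equation}\label{eq.derivative}
|z\,\partial_zF(z,\zeta)|\lesssim|z|^{\gamma/2}\min(1,\theta+|\zeta|)^{-n-\gamma}\,.
\end{equation}
Assumption~\ref{ass} persists when $h$ decreases and $V$ is fixed. So~\eqref{eq.derivative} holds for all $z=h'^2e^{-i\theta}$ with $h'\leq h$.

We integrate~\eqref{eq.derivative} along the arc from $h^2$ to $h^2e^{-i\pi/4}$, then along the ray to $h'^2e^{-i\pi/4}$, and then along the arc back to $h'^2$. We let $h'\to0$. The last arc does not contribute in the limit. By the leading order Weyl law for the fixed smooth potential $V$, $F(h'^2,\zeta)$ tends to $\int(\lambda-\zeta)^{-n}\dx\mathsf n_0(\lambda)$. Here $\mathsf n_0$ is the image of $(2\pi)^{-d}\dx x\dx\xi$ on $[0,1]^d\times\R^d$ under $|\xi|^2+V(x)$. If $\mathsf n$ denotes the measure $I\mapsto h^d\Tr\one_I(H)$, we obtain
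\begin{equation}\label{eq.stieltjes}
\Big|\int\frac{\dx(\mathsf n-\mathsf n_0)(\lambda)}{(\lambda-\zeta)^n}\Big|\lesssim h^\gamma|\zeta|^{1-n-\gamma}\,,\qquad\zeta\in\mathcal C\,.
\end{equation}

\smallskip\noindent\textbf{The Tauberian step.}
For $\lambda\geq-M$, let
\[
f(\lambda)=\frac1\pi\Im\int_{\mathcal C}\frac{(-\zeta)^{n-1}}{(\lambda-\zeta)^n}\dx\zeta\,.
\]
Since $\gamma>1$, it follows from~\eqref{eq.stieltjes} that
\[
\Big|\int f\dx(\mathsf n-\mathsf n_0)\Big|\lesssim h^\gamma\int_{\mathcal C}|\zeta|^{-\gamma}|\mathrm d\zeta|\lesssim h\,.
\]
For $\lambda\neq0$, the substitution $t=-\zeta/(\lambda-\zeta)$ gives
\[
f(\lambda)-\one_{\lambda<0}=\frac1\pi\Im\Big(\log(1-t_*)+\sum_{l=1}^{n-1}\frac{t_*^l}l\Big)\,,\qquad t_*=\frac{-ih}{\lambda-ih}\,.
\]
Hence $|f(\lambda)-\one_{\lambda<0}|\lesssim h^n|\lambda-ih|^{-n}$, and this remains true at $\lambda=0$. The integral of this bound against $\mathsf n$ is $\O(h)$, by Proposition~\ref{prop.key} i.\ with $\mu=h$. The same is true for $\mathsf n_0$, which has a bounded density near $0$. Thus $(\mathsf n-\mathsf n_0)(-\infty,0)=\O(h)$.
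\end{proof}

\subsection{Comparison of boundary conditions}
Let $Q_0=(0,\frac12)^d$. We denote by $N^{\mathsf D}(V)$ and $N^{\mathsf N}(V)$ the numbers of negative eigenvalues of $P^2+V$ on $Q_0$, with Dirichlet and Neumann conditions. Functions on $Q_0$ are identified with functions on $\R^d/\Z^d$ which are even in each variable. This extension does not increase the $C^s$ norm.

\begin{lemma}\label{lem.DN}
If $\|V\|_{C^s(Q_0)}\leq M$ and $h\leq1$, then $N^{\mathsf N}(V)\leq N^{\mathsf D}(V-Ch^{2s})+Ch^{1-d}$.
\end{lemma}

\begin{proof}
Let $\mathfrak q$ be the quadratic form of $P^2+V$ on the torus, and write $g,\phi$ for $g(P),\phi(P)$. The first bound of~\eqref{eq.high} still holds. Decomposing $u=gu+\phi^2u$, we find
\begin{align*}
\|Pu\|^2&\geq\|Pgu\|^2+(3M+1)\|\phi u\|^2\,,\\
\langle u,Vu\rangle&\geq\langle gu,Vgu\rangle-3M\|\phi u\|^2-Ch^s\|gu\|\,\|\phi u\|\,.
\end{align*}
Hence $\mathfrak q(u)\geq\mathfrak q(gu)-Ch^{2s}\|gu\|^2$. Consequently $g$ is injective on the negative spectral subspace of the Neumann problem. Its image is a space of cosine polynomials of degree $\O(1/h)$, on which $\mathfrak q-Ch^{2s}$ is negative definite. For such polynomials, vanishing on $\partial Q_0$ amounts to $\O(h^{1-d})$ linear conditions. The min-max principle concludes the proof.
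\end{proof}

\begin{proposition}\label{prop.cube}
If $\|V\|_{C^s(Q_0)}\leq M$, $V\leq-1/M$ and $0<h\leq M$, then both $N^{\mathsf D}(V)$ and $N^{\mathsf N}(V)$ are equal to $\W_h(V,Q_0)+\O(h^{1-d})$.
\end{proposition}

\begin{proof}
We may assume that $h$ is small. Put $\widetilde V=\varphi(2h^{1/s}D)V$. Then $\|V-\widetilde V\|_\infty\lesssim h$, and $V_\pm=\widetilde V\pm C'h$ satisfy Assumption~\ref{ass}, with a larger $M$. Bracketing in each fiber gives
\[
2^dN^{\mathsf D}(V_\pm)\leq\Tr\one_{P^2+V_\pm<0}\leq2^dN^{\mathsf N}(V_\pm)\,.
\]
Since $h^{2s}\leq h$, Lemma~\ref{lem.DN} shows that, for $C'$ large enough,
\[
N^{\mathsf N}(V_+)-Ch^{1-d}\leq N^{\mathsf D}(V)\leq N^{\mathsf N}(V)\leq N^{\mathsf D}(V_-)+Ch^{1-d}\,.
\]
It remains to apply Proposition~\ref{prop.periodic} to $V_\pm$, and to note that $\W_h(V_\pm,Q_0)=\W_h(V,Q_0)+\O(h^{1-d})$.
\end{proof}

\subsection{Application}

\begin{proof}[Proof of Theorem~\ref{th.main}]
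We may take $E=0$. Let $r_0=h^{2/(2+s)}$, and cut $\Omega$ into unit cubes. We keep a cube $Q$ of side $r$ if $\inf_Q|V|\geq r^s$ or if $r\leq r_0$. Otherwise we cut it into $2^d$ equal cubes and repeat.

Each kept cube has $r>r_0/2$. It satisfies $\sup_Q|V|\lesssim r^s$, since either $r=1$ or its parent was not kept. Hence $|V|+r_0^s\approx r^s$ on $Q$. We rescale $Q$ to $Q_0$ and divide the operator by $r^s$. The new potential is bounded in $C^s$, and the new semiclassical parameter is $h_Q\approx hr^{-1-s/2}\lesssim1$.

The Dirichlet and Neumann counts on $Q$ are then both $\W_h(V,Q)+\O(h_Q^{1-d})$. If $V\leq-r^s$ on $Q$, this is Proposition~\ref{prop.cube}. If $V\geq r^s$ on $Q$, all three quantities vanish. In the remaining case $r\leq r_0$, so that $h_Q\approx1$ and all three are $\O(1)$. Moreover,
\[
h_Q^{1-d}\approx h^{1-d}r^{(d-1)(1+s/2)}\approx h^{1-d}\int_Q\big(|V|+r_0^s\big)^{\frac{d-1}2-\frac1s}\dx x\,.
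\]
The exterior of $\Omega$ carries no negative spectrum. We conclude by Dirichlet--Neumann bracketing and summation over $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.surface}]
A $C^s$ metric admits isothermal coordinates of class $C^{1,s}$, by the theorem of Korn and Lichtenstein (see~\cite{Ch}). So $\Sigma$ is a compact Riemann surface, and in holomorphic charts the metric is $w|\mathrm dz|^2$, with $w\in C^s$ positive. The Dirichlet integral is conformally invariant. On a coordinate square, the eigenvalues below $\lambda$ are thus counted by the negative eigenvalues of $\lambda^{-1}D^2-w$.

Let $f$ be a non-constant meromorphic function on $\Sigma$. For a finite critical value $p$ of $f$, let $U_n(p)$ be the block of $3\times3$ dyadic squares of side $2^{-n}$ whose central half-open square contains $p$. Let $U_n(\infty)$ be the exterior of $[-2^n,2^n]^2$. Fix a large $n_0$. The complement of the sets $U_{n_0}(p)$, $p=\infty$ included, is a finite union of squares over which $f$ is unbranched. Proposition~\ref{prop.cube} applies to each of their lifts, with an error $\O(\lambda^{1/2})$.

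Near a point above $p$, we have $f=p+t^k$, or $f=t^{-k}$ if $p=\infty$, in a holomorphic coordinate $t$. The set $U_n(p)\setminus U_{n+1}(p)$ consists of $\O(1)$ squares. Their sides are comparable to their distance from $p$, or from $0$ if $p=\infty$. On a lift of such a square, rescaled to $Q_0$ in the coordinate $f$, the conformal factor is $2^{-2n/k}\tilde w$, with $\tilde w$ and $1/\tilde w$ uniformly bounded in $C^s$. Proposition~\ref{prop.cube}, with $h=2^{n/k}\lambda^{-1/2}$, gives an error $\O(2^{-n/k}\lambda^{1/2})$ as long as $h\leq1$. These errors are summable in $n$.

We stop when $h\approx1$. In the coordinate $t$, the remaining component of $f^{-1}(U_n(p))$ is a uniformly Lipschitz domain dilated by $\lambda^{-1/2}$. It has area $\O(1/\lambda)$, and $\O(1)$ Neumann eigenvalues below $\lambda$. Bracketing concludes the proof.
\end{proof}

\section{Trapping by oscillations}\label{sec.counter}

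We prove Proposition~\ref{prop.counter}. An oscillation of wavelength $\ell$ and amplitude $\ell^s$ can guide waves along spheres of radius $\ell^{1-s}$. We tune many such guides to the same energy.

\subsection{Construction of the potential}
Let $V_0$ be smooth, equal to $-1$ for $|x|\leq1$ and to $1$ for $|x|\geq2$, with $0$ as a regular value. Choose disjoint closed balls $\mathcal B_n$ in the unit ball, of radii $R_n$. Choose small numbers $\ell=\ell(n)\to0$ such that $R_n\geq1/|\log\ell|$, and put
\[
K=|\log\ell|^2\,,\qquad h=\ell^{1+s/2}/K\,,\qquad\varrho=\ell^{1-s}\,.
\]
Then $h\ll\ell\ll\varrho\ll R_n$. We place in $\mathcal B_n$ a family of $\approx(R_n/\varrho)^d$ disjoint balls of radius $3\varrho$. In each of them we use polar coordinates $(r,\omega)$ about its center. The radii
\[
r_m=h\Big(m(m+d-2)+\frac{(d-1)(d-3)}4\Big)^{1/2}\,,\qquad m\geq1\,,
\]
have spacing $\approx h$. We can therefore select $\approx\varrho/\ell$ of them in $[\varrho,2\varrho]$, at mutual distance at least $4\ell$. Let $\chi\in C_c^\infty(-2,2)$ be equal to $1$ on $[-1,1]$. For each selected radius, put $y=(r-r_m)/\ell$ and
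\[
v=\chi(y)\Big(\frac{h^2}{\ell^2}\big(4K^2y^2-2K\big)+1-\frac{r_m^2}{r^2}\Big)\,.
\]
Since $h^2K^2/\ell^2=\ell/\varrho=\ell^s$, we have $|v|\lesssim\ell^s$ and $|\nabla v|\lesssim\ell^{s-1}$. These functions are bounded in $C^s$ and have disjoint supports. Adding all of them to $V_0$, for all $n$, we obtain $V\in C^s$. If the $\ell(n)$ are small enough, $V\leq-1/2$ in the unit ball.

\subsection{Completion of the proof}
Let $\tilde\chi\in C_c^\infty(-1,1)$ be equal to $1$ on $[-\frac12,\frac12]$. For a spherical harmonic $Y$ of degree $m$, put
\[
u=r^{-\frac{d-1}2}\,\tilde\chi(y)\,e^{-Ky^2}\,Y(\omega)\,.
\]
On the factor $\tilde\chi(y)e^{-Ky^2}$, the operator $H_h=-h^2\Delta+V$ acts as
\[
-h^2\partial_r^2+\frac{r_m^2}{r^2}-1+v=\frac{h^2}{\ell^2}\big(-\partial_y^2+4K^2y^2-2K\big)\,,
\]
which annihilates $e^{-Ky^2}$. Hence $\|H_hu\|\lesssim Ke^{-K/4}\|u\|$, and $\|H_hu\|\leq h^{10}\|u\|$ for large $n$. For distinct shells or orthogonal harmonics, the functions $u$ are orthogonal, and so are their images. Each shell carries $\gtrsim(\varrho/h)^{d-2}$ harmonics. The number $\mathcal N$ of eigenvalues of $H_h$ in $[-h^{10},h^{10}]$ thus satisfies
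\[
\mathcal N\gtrsim\Big(\frac{R_n}\varrho\Big)^d\,\frac\varrho\ell\,\Big(\frac\varrho h\Big)^{d-2}=R_n^d\,h^{-d}\ell^{2s}K^{-2}\gtrsim h^{-d+\frac{4s}{2+s}}\,|\log h|^{-d-4}\,.
\]

It remains to move this cluster across the energy $0$. As $V=1$ outside a compact set, we have $H_{h_1}\geq1/2$ for some large $h_1$. Let $h_\pm^2=h^2\pm h^5$. Since $H_h$ is affine in $h^2$, there are $t,t'\approx h^5$ such that
\[
H_h\geq(1-t)H_{h_-}+t/2\,,\qquad H_{h_+}\geq(1-t')H_h+t'/2\,.
\]
By the min-max principle, $N_{h_-}(0)\geq\operatorname{rank}\one_{H_h\leq h^{10}}$ and $N_{h_+}(0)\leq\operatorname{rank}\one_{H_h<-h^{10}}$. So $N_{h_-}(0)-N_{h_+}(0)\geq\mathcal N$, whereas $\W_{h_-}(0)-\W_{h_+}(0)=\O(h^{3-d})$. For large $n$, the Weyl remainder is therefore at least $\mathcal N/3$ at one of the two values $h_\pm$. This proves Proposition~\ref{prop.counter}. \qed

\end{document}
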